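# One Brownian motion in a small disc mixes the two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations with no-slip boundary conditions, driven by the rank-one white noise $\sigma g(x)\dot\beta(t)$. The profile $g$ is smooth and supported in an arbitrarily small disc. We prove that for generic $g$ there is a unique invariant measure and a spectral gap. The same $g$ works for every viscosity, every amplitude $\sigma\ne0$ and every regular domain, bounded or not. Linear damping is needed only when the Poincaré inequality fails. We prove the same result for the damped Burgers and hyperviscous Burgers equations on the line.

## 1. Introduction

### 1.1 Results

Fix a disc $\omega=\{|x|<r_0\}\subset\mathbb R^2$. Let $X$ be the Fréchet space of smooth divergence-free vector fields supported in $\bar\omega$. Call $D\supset\bar\omega$ *admissible* if it is one of the following:

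- a connected open subset of $\mathbb R^2$ with uniformly $C^2$ boundary, where $D=\mathbb R^2$ is allowed;
- a flat torus, in which case all velocity fields have mean zero.

For $g\in X$ and one real Brownian motion $\beta$, consider
$$du+(-\nu\Delta u+au+u\cdot\nabla u+\nabla\pi)\,dt=\sigma g\,d\beta,\qquad \operatorname{div}u=0,\qquad u|_{\partial D}=0.\tag{1.1}$$
Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the divergence-free test fields, and let $\|\cdot\|$ be the $L^2$ norm. We assume $\nu>0$, $a\ge0$ and, for some $\gamma>0$,
$$\mathcal E(u):=\nu\|\nabla u\|^2+a\|u\|^2\ge\gamma\|u\|^2\qquad(u\in V).\tag{1.2}$$
Thus $a=0$ is allowed in bounded domains, channels and tori, and any $a>0$ is allowed in general.

Let $P_t$ be the Markov semigroup of (1.1) on $H$. Given $\eta,p>0$, put $W(u)=e^{\eta\|u\|^2}$ and
$$\|\varphi\|_W=\sup_H\frac{|\varphi|}{W},\qquad[\varphi]=\sup_{u\ne u'}\frac{|\varphi(u)-\varphi(u')|}{\|u-u'\|^p\,(W(u)+W(u'))},\qquad\|\varphi\|_*=\|\varphi\|_W+[\varphi].$$

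**Theorem A.** *There is a dense $G_\delta$ set $\mathcal G\subset X$, depending only on $\omega$, with the following property. Let $g\in\mathcal G$, let $D$ be admissible, let $\nu,a$ satisfy (1.2), and let $\sigma\neq0$. Then (1.1) has a unique invariant probability measure $\mu$ on $H$, and there are $\eta,p,c,C>0$ such that*
$$\|P_t\varphi-\mu(\varphi)\|_*\le Ce^{-ct}\|\varphi\|_*\qquad(t\ge0).\tag{1.3}$$
*For every $u_0\in H$ and every bounded Lipschitz $\varphi$,*
$$|P_t\varphi(u_0)-\mu(\varphi)|\le Ce^{-ct}(1+\|u_0\|^2)\,(\|\varphi\|_\infty+\operatorname{Lip}\varphi).\tag{1.4}$$
*For fixed $D,\nu,a,\sigma$, these conclusions also hold for all profiles in $X$ that are sufficiently $C^2$-close to $g$. Hence they hold on an open dense subset of $X$.*

**Theorem B.** *Let $r\in\{1,2\}$ and let $\omega\subset\mathbb R$ be a bounded open interval. For $g$ in a dense $G_\delta$ subset of the smooth functions supported in $\bar\omega$, and for all $\nu,a>0$ and $\sigma\ne0$, the conclusions of Theorem A hold in $H=L^2(\mathbb R)$ for*
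$$du+\big(\nu(-\partial_x^2)^ru+au+uu_x\big)\,dt=\sigma g\,d\beta .$$

### 1.2 Previous results

*Degenerate noise.* In bounded domains, exponential mixing for the white-forced Navier–Stokes equations is classical when the number of forced modes is large, depending on the viscosity; see [KS]. Hairer and Mattingly [HM1, HM2] proved that on the torus four Fourier modes suffice at every viscosity. Kuksin, Nersesyan and Shirikyan [KNS] obtained a counterpart for bounded noise. These results use explicit interactions of Fourier modes, and the force acts on the whole torus.

*Localized noise.* Shirikyan [S] proved exponential mixing in bounded no-slip domains for bounded, space-time localized noise with sufficiently many modes. Liu, Xiang and Zhang treated localized white noise for the one-dimensional Allen–Cahn equation [LXZ1]. For Navier–Stokes [LXZ2], they treated bounded domains with slip conditions, where white noise with sufficiently many modes is first smoothed by a heat equation. They single out direct forcing by localized white noise, and the no-slip condition, as remaining problems.

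*Unbounded domains.* Exponential mixing is known for Navier–Stokes with bounded noise [N] and for the white-forced Ginzburg–Landau equation [NZ1]. For white-forced fluid equations, the known rates in the present setting are polynomial and require sufficiently many forced modes. They are due to:

- Gao [G], for the damped hyperviscous Burgers equation on $\mathbb R$;
- Gao and Li [GL], for damped viscous conservation laws, including the Burgers equation;
- Nersesyan and Zhao [NZ2], for the damped Navier–Stokes equations on $\mathbb R^2$;
- Zhao [Z], for no-slip channels and other Poincaré domains.

### 1.3 What is new

To our knowledge, Theorem A is the first result for the white-forced Navier–Stokes equations that gives any one of the following:

1. mixing at every viscosity under noise localized in physical space;
2. mixing in a no-slip domain with a finite number of Brownian motions independent of the viscosity;
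3. mixing at every viscosity with a single Brownian motion, even on the torus;
4. an exponential rate in unbounded domains without a large-dissipation assumption.

For the equation of [G], Theorem B replaces many modes by one, and the polynomial rate by an exponential one.

Unlike several of the works above, we do not include a deterministic force. Our profiles are generic rather than explicit, and the constants $c,C$ are not quantitative.

### 1.4 Method

We first show that the linearized equation is almost surely approximately controllable. As in Mattingly and Pardoux [MP], quadratic variation shows that an obstructing adjoint solution $\rho$ annihilates a sequence of Lie brackets. We do not try to prove that these brackets span a dense subspace. Instead we use the fact that *$\rho$ is smoother than $g$*. A tiny oscillation in $g$ then makes one high-order bracket act on $\rho$ as a prescribed Reynolds stress. This forces the strain of $\rho$ to vanish in $\omega$, and unique continuation gives $\rho=0$. Producing low modes from quadratic interactions of oscillations is an idea familiar from geometric control [AS] and convex integration [DS].

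We then compensate a small change of the initial datum by a shift of the noise, following [HM1, S, KNS]. A weak-limit energy argument, related to [R], replaces compactness. We use Hölder observables because the energy gives only small moments of the linearized flow. The last step is a Harris-type argument in the spirit of [HM2].

## 2. Preliminaries

Let $\Pi:L^2\to H$ be the orthogonal projection. Fields orthogonal to $H$ are curl-free. Let $L$ be the self-adjoint operator on $H$ with form $\mathcal E$, and let $B(u,v)=\Pi(u\cdot\nabla v)$. We write $S(\rho)=\frac12(\nabla\rho+\nabla\rho^T)$, $x^\perp=(-x_2,x_1)$, and $\|\cdot\|_s$ for the norm of $H^s(\mathbb R^2)$.

In admissible domains the domain of $L$ embeds in $H^2(D)$ [FKS]. By interpolation, $V_s:=\operatorname{dom}L^{s/2}\subset H^s(D)$ for $0\le s\le2$. Let $V_{-s}$ be the dual of $V_s$. Incompressibility and Ladyzhenskaya's inequality give, for some $c_0>0$,
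$$\langle B(u,y),y\rangle=0,\qquad 2|\langle B(y,u),y\rangle|\le\mathcal E(y)+c_0\mathcal E(u)\|y\|^2.\tag{2.1}$$
The energy space $\mathcal Y=C([0,T];H)\cap L^2(0,T;V)$ embeds in $L^4((0,T)\times D)$.

We solve (1.1) pathwise. Put $b=\sigma\beta$ and $u=v+bg$, so that
$$v'+Lv=-bLg-B(u,u).\tag{2.2}$$
By the classical two-dimensional theory, for each $u_0\in H$ and each continuous $\beta$ with $\beta(0)=0$ there is a unique solution $v\in\mathcal Y$. It satisfies $v'\in L^2(0,T;V')$ and is locally bounded in $V$ for $t>0$. We write $u(t)=\Phi_t(u_0,\beta)$. Testing (2.2) with $v$ gives
$$\tfrac{d}{dt}\|v\|^2+2\mathcal E(v)\le C|b|\,\|v\|\,(1+|b|+\|v\|).\tag{2.3}$$

For $u,\tilde u\in\mathcal Y$ and $h\in L^2(0,T)$, the linear equation
$$\zeta'+L\zeta+B(\tilde u,\zeta)+B(\zeta,u)=\sigma h(t)g\tag{2.4}$$
is well posed in $\mathcal Y$. By (2.1),
$$\|\zeta(t)\|\le\big(\|\zeta(0)\|+|\sigma|\|g\|\|h\|_{L^1}\big)\exp\Big(\frac{c_0}2\int_0^t\mathcal E(u)\Big).\tag{2.5}$$
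Differences of solutions satisfy (2.4). The case $\tilde u=u$ is the *linearized equation*. For that case, define $\mathcal A_Th=\zeta(T)$ when $\zeta(0)=0$.

Let $\rho\in\mathcal Y$ solve the backward *adjoint equation*
$$-\rho'+L\rho=2\Pi(S(\rho)u).\tag{2.6}$$
Since $\langle B(u,\zeta)+B(\zeta,u),\rho\rangle=-2\int S(\rho)u\cdot\zeta$, we have
$$\langle\mathcal A_Th,\rho(T)\rangle=\sigma\int_0^Th(t)\langle g,\rho(t)\rangle\,dt.\tag{2.7}$$

Write $\delta_\ell f(t)=f(t+\ell)-f(t)$. Call a path $\beta$ *typical* if it is locally $C^{1/3}$ and, along $\ell=2^{-j}\to0$, the measures $\ell^{-1}(\delta_\ell\beta)^2dt$ converge weakly to $dt$ on bounded intervals. Brownian paths are almost surely typical. Indeed, the mass of an interval $I$ has mean $|I|$ and variance at most $4|I|\ell$, and Borel–Cantelli applies to all rational intervals.

## 3. The adjoint equation

In this section $\beta$ is a typical path, $u=\Phi(u_0,\beta)$, and $\rho$ solves (2.6). Local statements in time refer to the open interval $(0,T)$.

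**Lemma 1.** *Both $v$ and $\rho$ belong to $C^{7/12}_{\rm loc}(V_{3/2})$.*

*Proof.* Since $V\subset L^8$ and $V_{1/4}\subset L^{8/3}$, the right side of (2.2) is locally bounded in $V_{-1/4}$. The bound $\|e^{-tL}\|_{V_{-1/4}\to V_{3/2}}\le Ct^{-7/8}$ shows that $v$ is locally bounded in $V_{3/2}\subset L^\infty$. Hence the right side of (2.6) lies in $L^2_{\rm loc}(H)$, and $\rho$ is locally bounded in $V$. Both right sides are therefore locally bounded in $H$.

Suppose $\pm z'+Lz=G$ with $G\in C^\alpha_{\rm loc}(H)$ and $0\le\alpha<3/4$, where $\alpha=0$ means locally bounded. We claim that $z\in C^{\alpha+1/4}_{\rm loc}(V_{3/2})$.

By time reversal we may take the plus sign. Near a given time, $L^{3/4}z$ differs by a smooth function from $K*(\theta G)$. Here $\theta$ is a time cutoff and $K(t)=1_{t>0}L^{3/4}e^{-tL}$. From $\|K(t)\|\le Ct^{-3/4}$ and $\|K'(t)\|\le Ct^{-7/4}$ we get $\|\delta_\ell K\|_{L^1}\le C\ell^{1/4}$. The second differences $\delta_\ell K*\delta_\ell(\theta G)$ are thus $O(\ell^{\alpha+1/4})$, which proves the claim.

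The bilinear terms in (2.2) and (2.6) are bounded maps $V_{3/2}\times V_{3/2}\to H$. Apply the claim successively with $\alpha=0,\frac14,\frac13$. ∎

Define the brackets and their pairings with $\rho$ by
$$f_0=g,\qquad f_{n+1}=\Pi\operatorname{div}(g\otimes f_n+f_n\otimes g),\qquad I_n(g,\rho)=\int S(\rho)g\cdot f_n\,dx.$$
Each $f_n$ lies in $H$ and is smooth in the interior of $D$. It need not satisfy the no-slip condition.

**Lemma 2.** *If $\langle\rho(t),g\rangle=0$ on $(0,T)$, then $I_n(g,\rho(t))=0$ for all $n\ge0$ and $t\in(0,T)$.*

*Proof.* We have $\langle\rho,f_{n+1}\rangle=-2I_n(g,\rho)$. So it suffices to show, for $f\in H$, that $\langle\rho,f\rangle\equiv0$ implies $\langle S(\rho)g,f\rangle\equiv0$.

Take $\theta\in C_c^\infty(0,T)$ and put $z=\theta\rho$. Then $-z'+Lz=G:=bY_1+Y_2$, where
$$Y_1=2\theta\,\Pi(S(\rho)g),\qquad Y_2=2\theta\,\Pi(S(\rho)v)-\theta'\rho .$$
By Lemma 1, $z,Y_1,Y_2\in C^{7/12}(\mathbb R;H)$. Hence $\delta_\ell G=(\delta_\ell b)Y_1+O(\ell^{7/12})$. Along $\ell=2^{-j}$ this gives $\|\delta_\ell G\|_{L^2H}\le C\ell^{1/2}$ and
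$$\ell^{-1}\int\langle\delta_\ell G,f\rangle^2dt\longrightarrow\sigma^2\int\langle Y_1,f\rangle^2dt.\tag{3.1}$$

On the other hand, $\langle z',f\rangle=0$, so $\langle\delta_\ell G,f\rangle=\langle L\delta_\ell z,f\rangle$. The functions $\delta_\ell z'$ and $L\delta_\ell z$ are orthogonal in $L^2(\mathbb R;H)$, so $\|L\delta_\ell z\|_{L^2H}\le\|\delta_\ell G\|_{L^2H}$. For every $\tilde f\in V_2$ it follows that
$$\|\langle\delta_\ell G,f\rangle\|_{L^2}\le C\ell^{1/2}\|f-\tilde f\|+C\ell^{7/12}\|L\tilde f\|.$$
Since $V_2$ is dense in $H$, the limit in (3.1) is zero. As $\theta$ is arbitrary, the lemma follows. ∎

For $R\in\mathbb N$ let $\omega_R=\{|x|<r_0+1/R\}$. Fix $\chi_R\in C_c^\infty(\omega_R)$ equal to $1$ near $\bar\omega$. The next lemma says that $\rho$ is $3/2$ derivatives smoother than $g$.

**Lemma 3.** *For integers $m\ge3$ and $R\ge1$ there is a nondecreasing function $\Lambda_{m,R}$, independent of $D$, with the following property. Assume that $\omega_R\subset D$, $1/R\le\nu\le R$, $a\le R$ and $J=[t_0-\frac1R,t_0+\frac1R]\subset(0,T)$. Assume also that $|b|$, $\|u\|_{H^{3/2}(\omega_R)}$ and $\|\rho\|_{H^{3/2}(\omega_R)}$ are at most $R$ on $J$. Then*
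$$\|\chi_R\rho(t_0)\|_{m+3/2}\le\Lambda_{m,R}(\|g\|_m).\tag{3.2}$$

*Proof.* We use the following interior estimate. Suppose that on a cylinder $z$ is divergence-free and $\pm\partial_tz-\nu\Delta z-F$ is curl-free. Then on any smaller cylinder
$$\|z\|_{L^\infty H^{s+1/4}}\le C\big(\|z\|_{L^\infty H^s}+\|F\|_{L^\infty H^{s-3/2}}\big),\tag{3.3}$$
where the norms on the right refer to the larger cylinder.

To prove it, let $\xi=\operatorname{curl}z$ and let $\theta$ be a space-time cutoff. The right side of (3.3) bounds $(\pm\partial_t-\nu\Delta)(\theta\xi)$ in $L^\infty H^{s-5/2}(\mathbb R^2)$. The heat semigroup gains $7/4$ derivatives at the integrable cost $t^{-7/8}$, so $\theta\xi$ is bounded in $L^\infty H^{s-3/4}$. Interior elliptic regularity for $\Delta z=\nabla^\perp\xi$ gives (3.3).

Apply (3.3) to $v$, with $F=\nu b\Delta g-au-\operatorname{div}(u\otimes u)$ and $s=\frac32,\frac74,\dots,m-\frac12$. Each of these $H^s$ is an algebra, and $\|\Delta g\|_{s-3/2}\le\|g\|_m$. We obtain a bound for $v$, and hence for $u$, in $L^\infty H^{m-1/4}$.

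Next apply (3.3) to $\rho$, with $F=2S(\rho)u-a\rho$ and $s=\frac32,\frac74,\dots,m+\frac54$. Multiplication by $u$ is bounded on $H^{s-3/2}$ because $0\le s-\frac32\le m-\frac14$. We obtain a bound for $\rho$ in $L^\infty H^{m+3/2}$.

Choose the finitely many nested cylinders to contain $\{t_0\}\times\operatorname{supp}\chi_R$. All constants then depend only on $m$, $R$ and an upper bound for $\|g\|_m$. The bound holds at the time $t_0$ because $\rho$ is continuous in $L^2$. ∎

The same bootstrap works on any disc in $D$. Thus all spatial derivatives of $u$ and $\rho$ are locally bounded in $(0,T)\times D$.

The next lemma is a variant of known unique continuation results for Stokes systems [FL, F]. We include the short proof.

**Lemma 4.** *If $\nabla\rho=0$ on $(0,T)\times\omega$, then $\rho=0$.*

*Proof.* We recall the classical Carleman estimates [LL, Y]. Let $\phi(t,x)$ be smooth, with $\nabla_x\phi\ne0$ on a compact set. Fix a large $\kappa$ and put $|z|_\tau=\|\exp(\tau e^{\kappa\phi})z\|_{L^2_{t,x}}$. For large $\tau$ and $z$ supported in that set,
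$$\tau^3|z|_\tau^2+\tau|\nabla z|_\tau^2+\tau^{-1}|\nabla^2z|_\tau^2\le C|Mz|_\tau^2,\qquad M=\Delta\ \text{ or }\ M=\partial_t+\nu\Delta .\tag{3.4}$$

Suppose that $\nabla\rho=0$ on $(0,T)\times B(x_0,r)$, and let $B(x_0,r')\Subset D$ be a larger disc. On it write $\rho=c(t)+\nabla^\perp\Psi$, with $\Psi=0$ on $B(x_0,r)$. Put $\xi=\Delta\Psi=\operatorname{curl}\rho$. Since $2S(\rho)u=u\cdot\nabla\rho+\sum_ju_j\nabla\rho_j$, the curl of (2.6) gives, locally,
$$|\partial_t\xi+\nu\Delta\xi|\le C(|\nabla\xi|+|\nabla^2\Psi|).$$

Fix $t_0\in(0,T)$ and let $\phi=r'^2-|x-x_0|^2-N(t-t_0)^2$. Take $N$ so large that $\{\phi\ge0\}\subset(0,T)\times D$. Let $\theta$ be a cutoff supported in $\{\phi>0\}$ and equal to $1$ on $\{\phi\ge\varepsilon\}$. Put $E_\tau=\exp(2\tau e^{\kappa\varepsilon})$. Applying (3.4) on $\{\phi\ge0,\ |x-x_0|\ge r\}$ gives
$$\tau^3|\theta\xi|_\tau^2+\tau|\nabla(\theta\xi)|_\tau^2\le C\big(|\nabla(\theta\xi)|_\tau^2+|\nabla^2(\theta\Psi)|_\tau^2+E_\tau\big),$$
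$$\tau^3|\theta\Psi|_\tau^2+\tau^{-1}|\nabla^2(\theta\Psi)|_\tau^2\le C\big(|\theta\xi|_\tau^2+E_\tau\big).$$
Insert the second inequality into the first and absorb. This yields $|\theta\xi|_\tau^2+|\theta\Psi|_\tau^2\le CE_\tau$. Letting $\tau\to\infty$ shows that $\Psi=0$ on $\{\phi>\varepsilon\}$.

Since $\varepsilon$ and $t_0$ are arbitrary, $\nabla\rho=0$ on $(0,T)\times B(x_0,r')$. By connectedness, $\nabla\rho=0$ everywhere. The only constant field in $V$ is zero. ∎

## 4. Generic profiles

Fix $R$ and write $\chi=\chi_R$. For admissible $D\supset\omega_R$, regard $P=\chi\Pi\chi$ as a self-adjoint operator on $L^2(\mathbb R^2;\mathbb R^2)$.

*The operator $P$ is bounded on $H^s(\mathbb R^2)$ for every real $s$, uniformly in $D$.* Indeed, $z=\Pi(\chi F)$ satisfies $\|z\|\le C\|F\|$ and $\Delta z=\nabla^\perp\operatorname{curl}(\chi F)$ in $\omega_R$. Interior elliptic estimates give the claim for integers $s\ge0$. Interpolation and duality give the rest.

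In this section we replace $f_n$ by $\chi f_n$, which does not change $I_n$. Then
$$f_{n+1}=Q(g,f_n),\qquad Q(g,f):=P\operatorname{div}(g\otimes f+f\otimes g).$$

**Lemma 5.** *Let $g_0\in X$, $\psi\in C_c^\infty(\omega)$, $|k|=1$, $m\ge3$ and $n=2m+2$. For $\lambda\ge1$ put*
$$w=\lambda^{-m-1}\nabla^\perp\big(\psi\sin(\lambda k\cdot x)\big)\in X.$$
*Then*
$$\Big|\lambda^{-2}I_n(g_0+w,\rho)-(-1)^{n/2}\int\big(S(\rho)k^\perp\!\cdot k^\perp\big)\,\psi^2(g_0\cdot k)^n\,dx\Big|\le C\lambda^{-1/2}\|\chi\rho\|_{m+3/2},$$
*where $C$ is independent of $\lambda$, $\rho$ and $D$.*

*Proof.* Normalize $\|\chi\rho\|_{m+3/2}=1$ and write $S=S(\chi\rho)$, so that $\|S\|_{m+1/2}\le C$. We have $\|w\|_{C^j}\le C\lambda^{j-m}$ and $\|w\|_s\le C\lambda^{s-m}$ for $j,s\ge0$.

Expand the brackets of $g_0+w$ as $f_j=\sum_df_j^d$, where $f_j^d$ is homogeneous of degree $d$ in $w$. With $Q_0=Q(g_0,\cdot)$,
$$f_0^0=g_0,\qquad f_0^1=w,\qquad f_{j+1}^d=Q_0f_j^d+Q(w,f_j^{d-1}).$$
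The fields $f_j^0$ do not depend on $\lambda$, and are bounded in every $H^s$ uniformly in $D$. By induction and the Leibniz rule,
$$\|f_j^d\|_s\le C\lambda^{j+s-dm}\qquad(s=0,1,2,\dots).\tag{4.1}$$

The part linear in $w$ is
$$f_n^1=2Q_0^nw+\sum_{j=1}^{n-1}Q_0^{\,n-1-j}Q(w,f_j^0).$$
The operators $Q_0$ and $Q(\cdot,f_j^0)$ map $H^{s+1}$ to $H^s$ for every real $s$. Hence
$$\|f_n^1\|_{-m-1/2}\le C\|w\|_{n-m-1/2}\le C\lambda^{3/2}.\tag{4.2}$$

We also need the leading part of $f_n^1$. If $f$ is divergence-free near $\bar\omega$, then $g_0\cdot\nabla f-f\cdot\nabla g_0$ is divergence-free and supported in $\bar\omega$. It is therefore fixed by $P$, and
$$Q_0f=g_0\cdot\nabla f-f\cdot\nabla g_0+2P(f\cdot\nabla g_0).$$
So on such fields $Q_0$ equals $g_0\cdot\nabla$ plus an operator of order zero. Consequently $\|f_n^1-2(g_0\cdot\nabla)^nw\|\le C\|w\|_{n-1}$. Since $n$ is even,
$$f_n^1=2(-1)^{n/2}\lambda^{n-m}(g_0\cdot k)^n\psi\,k^\perp\cos(\lambda k\cdot x)+O_{L^2}(\lambda^{n-m-1}).\tag{4.3}$$

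Now write
$$I_n(g_0+w,\rho)=\sum_d\int Sg_0\cdot f_n^d+\sum_d\int Sw\cdot f_n^d$$
and estimate the terms.

- The two terms with $d=0$ are $O(1)$.
- By (4.1), the terms with $d\ge3$ in the first sum and $d\ge2$ in the second are $O(\lambda^{n-3m})=O(1)$.
- By (4.2), $\int Sg_0\cdot f_n^1=O(\lambda^{3/2})$.
- By (4.1), $\|f_n^2\|_{-1}\le C(\|f_{n-1}^2\|+\|w\|_{L^\infty}\|f_{n-1}^1\|)\le C\lambda$. Hence $\int Sg_0\cdot f_n^2=O(\lambda)$.

One term remains. Since $w=\lambda^{-m}\psi k^\perp\cos(\lambda k\cdot x)+O_{L^\infty}(\lambda^{-m-1})$, formula (4.3) gives
$$\int Sw\cdot f_n^1=(-1)^{n/2}\lambda^2\int(Sk^\perp\!\cdot k^\perp)\,\psi^2(g_0\cdot k)^n\big(1+\cos(2\lambda k\cdot x)\big)\,dx+O(\lambda).$$
One integration by parts shows that the cosine contributes $O(\lambda)$. ∎

Call $(D,\rho)$ an *$R$-obstruction for $g$* if $D\supset\omega_R$ is admissible, $\rho\in V$, and
$$\|S(\rho)\|_{L^2(\omega)}\le R,\qquad\|\chi_R\rho\|_{m+3/2}\le\Lambda_{m,R}(\|g\|_m)\ \ \forall m\ge3,\qquad I_n(g,\rho)=0\ \ \forall n\ge0.$$

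**Proposition 6.** *There is a dense $G_\delta$ set $\mathcal G\subset X$ such that, for every $g\in\mathcal G$:*

1. *$\int x^\perp\cdot g\,dx\ne0$;*
2. *for every $R$, every $R$-obstruction for $g$ satisfies $S(\rho)=0$ in $\omega$.*

*Proof.* Fix $R$, a disc $E\subset\omega$ with rational centre and radius, and $k\in\{(1,0),(1,1)/\sqrt2\}$. Let $\mathcal N$ be the set of $g$ that have an $R$-obstruction with
$$\Big|\int_ES(\rho)k^\perp\!\cdot k^\perp\Big|\ge\frac1R.$$
We show that $\mathcal N$ is nowhere dense. Let $O\subset X$ be open and nonempty.

Let $g_*=\nabla^\perp\exp(-1/(r_0^2-|x|^2))$ in $\omega$, extended by zero. Then $g_*\cdot k\neq0$ almost everywhere in $\omega$. For any $g$, the zero sets in $\omega$ of $(g+tg_*)\cdot k$, $t\in\mathbb R$, are disjoint up to null sets. All but countably many of them are therefore null. So we can choose $g_0\in O$ with $g_0\cdot k\ne0$ almost everywhere in $\omega$.

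Choose $m\ge3$ such that $O$ contains a $C^{m-1}$-neighbourhood of $g_0$ in $X$, and put $n=2m+2$. Choose $\theta\in C_c^\infty(\{g_0\cdot k\ne0\})$ with $\|\theta^2-1_E\|\le1/(2R^2)$. Put $\psi=\theta\,(g_0\cdot k)^{-n/2}$ and let $g_\lambda=g_0+w$, with $w$ as in Lemma 5.

Then $g_\lambda\in O$ for large $\lambda$, and $\|g_\lambda\|_m\le C_0$ *with $C_0$ independent of $\lambda$*. By the uniform bounds on $P$, the field $g_\lambda$ has a neighbourhood $O_\lambda\subset O$ on which $\|g\|_m\le C_0+1$ and
$$|I_n(g,\rho)-I_n(g_\lambda,\rho)|\le\|S(\rho)\|_{L^2(\omega)}\quad\text{for all }D\text{ and }\rho.$$

Let $(D,\rho)$ be an $R$-obstruction for some $g\in O_\lambda$. Then $|I_n(g_\lambda,\rho)|\le R$, and Lemma 5 gives
$$\Big|\int_ES(\rho)k^\perp\!\cdot k^\perp\Big|\le\frac1{2R}+R\lambda^{-2}+C\lambda^{-1/2}\Lambda_{m,R}(C_0+1).$$
For large $\lambda$ this is less than $1/R$. Thus $O_\lambda\cap\mathcal N=\emptyset$, and $\mathcal N$ is nowhere dense.

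To obtain $\mathcal G$, remove from $X$ the closures of the countably many sets $\mathcal N$, and the closed hyperplane $\int x^\perp\cdot g=0$. The hyperplane is proper because it misses $g_*$. By Baire's theorem $\mathcal G$ is a dense $G_\delta$.

For $g\in\mathcal G$, every obstruction satisfies $S(\rho)k^\perp\cdot k^\perp=0$ in $\omega$ for both values of $k$. Since $S(\rho)$ is symmetric and trace-free, it vanishes in $\omega$. ∎

**Proposition 7.** *Let $g\in\mathcal G$. For every $u_0\in H$, every $T>0$ and every typical path, $\mathcal A_T$ has dense range in $H$.*

*Proof.* Let $\rho$ solve (2.6) with $\rho(T)$ orthogonal to the range. By (2.7), $\langle\rho(t),g\rangle=0$ for all $t$.

Fix $t\in(0,T)$. By Lemmas 1–3, $(D,\rho(t))$ is an $R$-obstruction for $g$ when $R$ is large. Hence $S(\rho(t))=0$ in $\omega$, so $\rho(t)=c(t)+\alpha(t)x^\perp$ there. Since $\int g=0$,
$$0=\langle\rho(t),g\rangle=\alpha(t)\int x^\perp\cdot g,$$
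and so $\alpha(t)=0$. Lemma 4 gives $\rho=0$ on $(0,T)$. By continuity, $\rho(T)=0$. ∎

## 5. Contraction of nearby solutions

From now on fix $g\in\mathcal G$ and $D,\nu,a,\sigma$. Set
$$\kappa_0=\sigma^2(1+\|g\|)^2,\qquad\eta=\frac{\gamma}{8\kappa_0},\qquad p=\min\Big\{\frac12,\frac{\eta e^{-\gamma}}{2c_0}\Big\}.$$

### 5.1 Moments

Itô's formula gives $d\|u\|^2+2\mathcal E(u)\,dt=\sigma^2\|g\|^2dt+dM$, where $d\langle M\rangle\le4\kappa_0\gamma^{-1}\mathcal E(u)\,dt$. Let $0<\theta\le2\eta$, and take either $q(s)=\theta e^{-\gamma(t-s)}$ or $q(s)=\theta$. In both cases $q^2d\langle M\rangle\le q\,\mathcal E(u)\,ds$ on $[0,t]$. Integrate $d(q\|u\|^2)$ and use the supermartingale $\exp(\int q\,dM-\frac12\int q^2d\langle M\rangle)$. This gives
$$\mathbb E\exp\Big(\theta\|u(t)\|^2+\frac\theta2\int_0^te^{-\gamma(t-s)}\mathcal E(u)\,ds\Big)\le2\exp\big(\theta e^{-\gamma t}\|u_0\|^2\big),\tag{5.1}$$
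$$\mathbb E\exp\Big(\theta\|u(t)\|^2+\theta\int_0^t\mathcal E(u)\,ds\Big)\le\exp\big(\theta\|u_0\|^2+\theta\kappa_0t\big).\tag{5.2}$$
For the difference of two solutions, (2.5) holds with either solution in the exponent. Hence
$$\|P_t\varphi\|_W\le2\|\varphi\|_W,\qquad[P_t\varphi]\le e^{\eta\kappa_0t}[\varphi].\tag{5.3}$$

### 5.2 Weak limits

Energy may escape to spatial infinity along a bounded sequence of initial data. The next lemma shows that its effect on the linearized flow is exponentially small in $T$.

**Lemma 8.** *Fix $T$, a continuous path $\beta$ and $h\in L^2(0,T)$. Let $u_j^0\rightharpoonup u^0$ and $\xi_j\rightharpoonup\xi$ in $H$, with $\|u_j^0\|\le R$ and $\|\xi_j\|\le1$. Let $0<d_j\to0$, and put*
$$u_j=\Phi(u_j^0,\beta),\qquad\tilde u_j=\Phi\Big(u_j^0+d_j\xi_j,\ \beta+d_j\int_0^\cdot h\Big),\qquad\zeta_j=\frac{\tilde u_j-u_j}{d_j}.$$
*Let $\zeta$ solve the equation linearized at $u=\Phi(u^0,\beta)$, with control $h$ and $\zeta(0)=\xi$. Then*
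$$\limsup_j\|\zeta_j(T)-\zeta(T)\|^2\le4e^{2c_0R^2-\gamma T}.$$

*Proof.* The function $\zeta_j$ solves (2.4) with coefficients $\tilde u_j,u_j$. By the energy estimates, $u_j$, $\tilde u_j$ and $\zeta_j$ are bounded in $\mathcal Y$. The differences $z_j=u_j-u$ and $y_j=\zeta_j-\zeta$ have time derivatives bounded in $L^2(0,T;V')$.

By the local Aubin–Lions lemma, $(z_j)$ and $(y_j)$ are precompact in $L^2((0,T)\times K)$ for every compact $K\subset D$. This allows passage to the limit in the weak formulations. By uniqueness for (2.2) and (2.4), $z_j\to0$ and $y_j\to0$ in these local spaces.

Suppose that $e\in\mathcal Y$ is fixed, that $a_j,c_j$ are bounded in $\mathcal Y$, and that $c_j\to0$ locally in the above sense. Then
$$\int_0^T\!\!\int_D\big(|a_j||\nabla e|+|e||\nabla a_j|\big)|c_j|\longrightarrow0.\tag{5.4}$$
To see this, approximate $\nabla e$ in $L^2$ and $e$ in $L^4$ by bounded functions of compact support, and use $\mathcal Y\subset L^4$.

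The energy identity for $z_j$ reads
$$\|z_j(T)\|^2+2\int_0^T\mathcal E(z_j)=\|z_j(0)\|^2-2\int_0^T\langle B(z_j,u),z_j\rangle .$$
The last integral tends to zero by (5.4). Hence $\limsup_j\int_0^T\mathcal E(z_j)\le2R^2$.

The equation for $y_j$ is
$$y_j'+Ly_j+B(\tilde u_j,y_j)+B(y_j,z_j)=-B(y_j,u)-B(\tilde u_j-u,\zeta)-B(\zeta,z_j).$$
By (5.4), the pairing of the right side with $y_j$ tends to zero in $L^1(0,T)$. So (2.1) and (1.2) give
$$\tfrac d{dt}\|y_j\|^2\le\big(-\gamma+c_0\mathcal E(z_j)\big)\|y_j\|^2+r_j,\qquad\|r_j\|_{L^1}\to0.$$
Since $\|y_j(0)\|\le2$, Gronwall's lemma finishes the proof. ∎

### 5.3 Shifting the noise

**Proposition 9.** *Let $K_R=9e^{(\eta+c_0)R^2}$. For all $R,T>0$ there is $\delta>0$ such that*
$$|P_T\varphi(u)-P_T\varphi(u')|\le K_R\,e^{-p\gamma T/2}\,[\varphi]\,\|u-u'\|^p$$
*whenever $\|u\|,\|u'\|\le R$ and $\|u-u'\|\le\delta$.*

*Proof.* Suppose not. Then the inequality fails for some observables $\varphi_j$ and points $u_j^0$, $u_j^0+d_j\xi_j$ in the ball of radius $R$, with $\|\xi_j\|=1$ and $d_j\to0$. Normalize so that $[\varphi_j]=1$ and $\varphi_j(0)=0$. Then $|\varphi_j|\le CW^2$. Pass to a subsequence with $u_j^0\rightharpoonup u^0$ and $\xi_j\rightharpoonup\xi$. We use the notation of Lemma 8, and write $\zeta^h$ to show the dependence on $h$. Fix $\varepsilon>0$.

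*Choice of the control.* Let $(e_i)$ be an orthonormal basis of $L^2(0,T)$, and let $N_i=\int_0^Te_i\,d\beta$. We claim that there is a random control
$$h=\sum_{i\le l}F_i(N_1,\dots,N_l)\,e_i,\quad F\in C_c^\infty(\mathbb R^l;\mathbb R^l),\qquad\text{with}\quad\mathbb E\|\zeta^h(T)\|^{2p}<\varepsilon .\tag{5.5}$$

We have $\zeta^h(T)=\zeta^0(T)+\mathcal A_Th$. By (2.5) and (5.2), $\|\zeta^h(T)\|\le(1+\|h\|_{L^2})Z$ for a random variable $Z$ with $\mathbb EZ^{4p}<\infty$.

Enumerate the finite rational combinations of the $e_i$ as $h_1,h_2,\dots$. Let $h^*$ be the first $h_i$ with $i\le i_0$ and $\|\zeta^{h_i}(T)\|^{2p}<\varepsilon/2$. Set $h^*=0$ if there is none. By Proposition 7 and dominated convergence, $\mathbb E\|\zeta^{h^*}(T)\|^{2p}<\varepsilon$ for large $i_0$.

The control $h^*$ is a bounded measurable function of $(N_i)_{i\ge1}$ with values in a finite-dimensional space. It is therefore a limit in probability of uniformly bounded controls of the form in (5.5). Dominated convergence proves the claim.

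*Cost of the shift.* Put $\beta^j=\beta+d_j\int_0^\cdot h$. The control need not be adapted, because $\Phi$ is defined pathwise. The shift replaces the Gaussian vector $N=(N_1,\dots,N_l)$ by $N+d_jF(N)$. It leaves the independent remainder $\beta-\sum_{i\le l}N_i\int_0^\cdot e_i$ unchanged.

For large $j$, the map $\mathrm{id}+d_jF$ is a diffeomorphism equal to the identity outside a fixed compact set. So the law of $\beta^j$ has density $1+O(d_j)$, uniformly, with respect to Wiener measure. By (5.1) with $\theta=2\eta$,
$$\mathbb E\varphi_j(\tilde u_j(T))=P_T\varphi_j(u_j^0+d_j\xi_j)+O(d_j).$$
For the same reason, $W(u_j(T))+W(\tilde u_j(T))$ has $L^2(\mathbb P)$ norm at most $4e^{\eta R^2}$ for large $j$. By Cauchy–Schwarz,
$$d_j^{-p}\big|P_T\varphi_j(u_j^0+d_j\xi_j)-P_T\varphi_j(u_j^0)\big|\le4e^{\eta R^2}\big(\mathbb E\|\zeta_j(T)\|^{2p}\big)^{1/2}+O(d_j^{1-p}).\tag{5.6}$$

*Passage to the limit.* By (2.5) and (5.2), $\sup_j\mathbb E\|\zeta_j(T)\|^{4p}<\infty$. Thus the variables $\|\zeta_j(T)\|^{2p}$ are uniformly integrable. Apply Lemma 8 to each path. Since $2p\le1$,
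$$\limsup_j\mathbb E\|\zeta_j(T)\|^{2p}\le\varepsilon+\big(4e^{2c_0R^2-\gamma T}\big)^p.$$
As $\varepsilon$ is arbitrary, the upper limit of the left side of (5.6) is at most $8e^{(\eta+c_0)R^2}e^{-p\gamma T/2}$. This contradicts the choice of the sequence. ∎

## 6. Proof of Theorem A

**Step 1: a global estimate for the Hölder seminorm.** Let $d(u,u')=\|u-u'\|^p(W(u)+W(u'))$, and let $u_t,u_t'$ be the solutions from $u,u'$ driven by the same noise. By (2.5), (5.1) and the choice of $p$,
$$\mathbb E\,d(u_1,u_1')\le2\|u-u'\|^p\big(W(u)^{e^{-\gamma}}+W(u')^{e^{-\gamma}}\big).$$
For a suitable $R_0$, this is at most $\frac12d(u,u')$ whenever $\max(\|u\|,\|u'\|)\ge R_0$.

For pairs in the ball of radius $R_0$, use Proposition 9 with $T=n$ if their distance is at most the corresponding $\delta_n$. Otherwise use (5.3). Together these three cases give
$$[P_n\varphi]\le\max\Big\{\tfrac12[P_{n-1}\varphi],\ \ K_{R_0}e^{-p\gamma n/2}[\varphi],\ \ 2\delta_n^{-p}\|\varphi\|_W\Big\}.$$
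By induction, $[P_n\varphi]\le\theta_n[\varphi]+C_n\|\varphi\|_W$, where $\theta_0=1$ and
$$\theta_n=\max\{\theta_{n-1}/2,\ K_{R_0}e^{-p\gamma n/2}\}\longrightarrow0.$$
Fix $n_0$ with $\theta_{n_0}\le1/4$. Iterating and using (5.3), we find $C_*>0$ such that
$$[P_T\varphi]\le\tfrac14[\varphi]+C_*\|\varphi\|_W\qquad\text{for all }T\in\{n_0,2n_0,\dots\}.\tag{6.1}$$

**Step 2: reaching a small ball.** Let $R,\delta>0$. If $\sup_{[0,T]}|b|\le\varepsilon$ and $\varepsilon$ is small, then (2.3) gives $\|u_T\|\le e^{-\gamma T/2}\|u_0\|+C\varepsilon$. Hence there are a multiple $T$ of $n_0$ and an event of probability $q>0$ on which $\|u_T\|\le\delta$ for all $\|u_0\|\le R$.

**Step 3: contraction.** By (5.1), there is $K\ge1$ with $P_tW\le W/4+K$ for all $t\ge1$. Choose constants in the following order:

- $M=16C_*$;
- $\delta>0$ with $2M(2\delta)^pe^{\eta\delta^2}\le1$;
- $T$ and $q$ from Step 2, for this $\delta$ and the ball $\{W\le8K\}$;
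- $\tau=q/(8K)$.

Write $\Sigma=W(u)+W(u')$ and define the seminorm
$$\mathsf N(\varphi)=\max\Big\{\frac{[\varphi]}M,\ \sup_{u,u'}\frac{|\varphi(u)-\varphi(u')|}{2+\tau\Sigma}\Big\}.$$
Suppose $\mathsf N(\varphi)\le1$. Then $\|\varphi-\varphi(0)\|_W\le4$, so (6.1) gives $[P_T\varphi]\le M/2$.

If $\Sigma\ge8K$, then
$$|P_T\varphi(u)-P_T\varphi(u')|\le2+\frac{\tau\Sigma}2\le\frac{2+4\tau K}{2+8\tau K}\,(2+\tau\Sigma).$$
If $\Sigma<8K$, then $|\varphi(u_T)-\varphi(u_T')|\le1$ on the event of Step 2. Therefore
$$|P_T\varphi(u)-P_T\varphi(u')|\le q+2(1-q)+4\tau K=2-\frac q2 .$$
It follows that $\mathsf N(P_T\varphi)\le\alpha\,\mathsf N(\varphi)$ for some $\alpha<1$. The seminorm $\mathsf N(\varphi)$ is equivalent to $\|\varphi-\varphi(0)\|_*$. Using (5.3) for intermediate times, we get
$$\|P_t\varphi-P_t\varphi(0)\|_*\le Ce^{-ct}\|\varphi\|_*.\tag{6.2}$$

**Step 4: the invariant measure.** Since $P_sW(0)\le2$, (6.2) gives
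$$|P_{t+s}\varphi(0)-P_t\varphi(0)|\le2Ce^{-ct}\|\varphi\|_*\qquad(s,t\ge0).$$
So the laws of the solution started at $0$ are Cauchy in the dual-Lipschitz metric, which is complete. Their limit $\mu$ is invariant by the Feller property, and $\mu(W)\le2$. Integrating (6.2) against $\mu$ bounds $|\mu(\varphi)-P_t\varphi(0)|$, and (1.3) follows.

If $\mu'$ is any invariant probability measure and $\varphi$ is bounded and Lipschitz, then $\mu'(\varphi)=\mu'(P_t\varphi)\to\mu(\varphi)$ by dominated convergence. Hence $\mu'=\mu$.

For (1.4), let $\|\varphi\|_\infty+\operatorname{Lip}\varphi\le1$ and put $y=e^{-\gamma t/2}\|u_0\|^2$. By (1.3) and (5.1), both at time $t/2$, the left side of (1.4) is at most $Ce^{-ct/2}e^{\eta y}$. Use this bound if $y\le1$, and the trivial bound $2\le2y$ otherwise. This gives (1.4) after decreasing $c$.

**Step 5: nearby profiles.** The constants $\eta,p,R_0,n_0$ can be kept for all profiles within $L^2$-distance $1$ of $g$. The assumption $g\in\mathcal G$ entered only through Proposition 9, with $R=R_0$ and $T=1,\dots,n_0$. So it suffices to prove that proposition, for fixed $R$ and $T$, for all profiles $C^2$-close to $g$.

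In its proof by contradiction, let the $j$-th equation have profile $g_j$, where $g_j\to g$ in $C^2$. By the energy estimate for (2.2), this changes $u_j$ by $o(1)$ in $\mathcal Y$ for each path. It also adds the term $\sigma h(g_j-g)$, which tends to zero, to the equation for $y_j$. Lemma 8 is therefore unchanged. The moment bounds are uniform in $j$, and Proposition 7 is applied only to the limiting profile $g$. The same contradiction results. ∎

## 7. Proof of Theorem B

By translation, assume $\omega=(-r_0,r_0)$. Take $H=L^2(\mathbb R)$, $V=H^r(\mathbb R)$, $\Pi=\mathrm{id}$, and
$$L=a+\nu(-\partial_x^2)^r,\qquad\mathcal E(u)=\langle Lu,u\rangle,\qquad B(u,y)=\tfrac13(2uy_x+u_xy).$$
Then $B(u,u)=uu_x$, $\langle B(u,y),y\rangle=0$ and $2\langle B(y,u),y\rangle=\int u_xy^2$. So (2.1)–(2.5) hold. The error terms in Lemma 8 are again of the form (5.4). Sections 5 and 6 therefore apply once Proposition 7 is established. We check its ingredients.

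*Brackets.* The adjoint equation is $-\rho'+L\rho=u\rho_x$. Put $f_0=g$, $f_{n+1}=(gf_n)_x$ and $I_n=\int\rho_xgf_n$. Since $V_s\subset H^s$ for $s\ge0$, the proofs of Lemmas 1 and 2 apply with $u\rho_x$ in place of $2S(\rho)u$.

*Smoothing.* Estimate (3.3) holds for $\pm\partial_tz+\nu(-\partial_x^2)^rz=F$, with $F$ measured in $L^\infty H^{s-2r+1/2}$. To see this, cut off $z$ directly. The commutator has order $2r-1$, and the semigroup gains $2r-\frac14$ derivatives at an integrable cost. For $s\le m-\frac12$ we have $\|\partial_x^{2r}g\|_{s-2r+1/2}\le\|g\|_m$. The same bootstrap gives Lemma 3.

*Genericity.* In Lemma 5 take $Q(g,f)=(gf)_x$ and $w=\lambda^{-m}\psi\cos\lambda x$. Here $Q_0=g_0\partial_x+g_0'$. The same estimates hold, and the main integral is $\int\rho_x\psi^2g_0^n$. In Proposition 6, take $g_*$ positive on $\omega$ and remove the hyperplane $\int g=0$. For generic $g$, an adjoint solution orthogonal to $g$ at all times then satisfies $\rho_x=0$ in $\omega$. Since $\int g\neq0$, it vanishes on $(0,T)\times\omega$.

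*Unique continuation.* For $r=1$, apply the parabolic estimate (3.4) directly to $\theta\rho$, as in Lemma 4.

For $r=2$ we use Treves' inequality [T]. For a polynomial $\mathsf p$, $z\in C_c^\infty(\mathbb R)$ and $\tau>0$, it states that
$$\tau^j\|e^{\tau x^2}\mathsf p^{(j)}(\partial_x)z\|^2\le C\|e^{\tau x^2}\mathsf p(\partial_x)z\|^2,$$
where $C$ depends only on the degree of $\mathsf p$. Fix $x_1>0$ and $t_0\in(0,T)$, and let $\phi=(x-x_1)^2-N(t-t_0)^2$. Take the Fourier transform in $t$ and use $j=3,4$. For compactly supported $z(t,x)$ and large $\tau$ we obtain
$$\tau^4\|e^{\tau\phi}z\|^2+\tau^3\|e^{\tau\phi}z_x\|^2\le C\|e^{\tau\phi}(\partial_t-\nu\partial_x^4)z\|^2$$
in $L^2_{t,x}$. The time dependence of $\phi$ contributes $O(\tau^2)\|e^{\tau\phi}z\|^2$, which has been absorbed.

Choose $N$ so large that $\{\phi\ge0,\ 0\le x\le x_1\}\subset(0,T)\times\mathbb R$. Apply the estimate to $z=\theta\rho\,1_{0<x<x_1}$, where $\theta$ is supported in $\{\phi>0\}$ and equals $1$ on $\{\phi\ge\varepsilon\}$. There is no jump at $x=0$, because $\rho$ vanishes on $\omega$. The terms $a\rho$ and $u\rho_x$ are absorbed. Letting $\tau\to\infty$ gives $\rho=0$ on $\{\phi>\varepsilon,\ 0<x<x_1\}$. Since $\varepsilon$, $t_0$ and $x_1$ are arbitrary, $\rho=0$ for $x>0$. The case $x<0$ is symmetric.

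Thus Proposition 7 holds for both equations, and Theorem B follows. ∎
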